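\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{nosep}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\seb}{\subseteq}
\newcommand{\setm}{\setminus}
\newcommand{\res}{\!\upharpoonright\!}
\newcommand{\tup}[1]{\langle#1\rangle}
\newcommand{\forces}{\Vdash}
\newcommand{\ZFC}{\textsf{ZFC}}
\newcommand{\PFA}{\textsf{PFA}}
\newcommand{\CH}{\textsf{CH}}
\newcommand{\GCH}{\textsf{GCH}}
\newcommand{\MA}{\textsf{MA}}
\newcommand{\dia}{\diamondsuit}
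\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\hht}{ht}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{A one element basis for the Suslin lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that it is consistent, relative to $\ZFC$, that there is a Suslin
  line which embeds into every Suslin line. In fact, Baumgartner's
  isomorphism theorem for sets of reals can hold for Suslin lines:
  consistently they exist, and any two which are Aronszajn, $\omega_1$-dense
  and non-stationary are isomorphic. In the same model the uncountable ccc
  linear orders have a basis with two elements. For the proof we begin with a
  free Suslin tree and add $\omega_2$-many isomorphisms, while preserving a
  weak form of freeness.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Baumgartner \cite{Ba73} says that consistently all
$\omega_1$-dense sets of reals are isomorphic. A single order then embeds into
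every uncountable set of reals, that is, these orders have a one element
\emph{basis}. Moore \cite{Mo06} proved that under $\PFA$ the Aronszajn lines
have a two element basis, formed by a Countryman line and its reverse. Recently
Polymeris \cite{Po}, and independently Moore and Todorcevic \cite{MT}, showed
that $\MA_{\omega_1}$ does not suffice for this, even for Countryman lines: it
is consistent with $2^{\omega_1}$-many of them, no two having a common
uncountable suborder.

These results leave out one classical kind of uncountable order. A linear order
is \emph{ccc} if it has no uncountable family of disjoint nonempty open
intervals, and a \emph{Suslin line} is a ccc linear order which is not
separable. The forcing axioms above deal with Suslin lines by destroying all of
them, so they do not tell us whether these lines can have a basis theorem of
their own.

Let us recall what is known. Baumgartner \cite{Ba82} stated that $\dia^+$ gives
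a \emph{minimal} Suslin line, one which embeds into all its uncountable
suborders. Lamei Ramandi found a gap in the argument, and a correct proof was
given by Soukup \cite{So1}. This concerns the suborders of one particular line.
Indeed, $\dia$ also gives a $2$-entangled Suslin line \cite{CLN} (see also
\cite{Kr20,MP}), and such a line has no minimal uncountable suborder. Soukup
\cite{So2} showed that there may be Suslin lines while none of them is minimal.
In another direction, Abraham and Shelah \cite{AS} and Krueger \cite{Kr22}
built models with a Suslin tree in which the Aronszajn trees \emph{without}
Suslin subtrees are all special, respectively all club-isomorphic.

The purpose of this paper is to obtain a basis theorem for the class of all
Suslin lines. As in Baumgartner's case, it comes from an isomorphism theorem.
We use the normalization that was used for Countryman lines in \cite{Mo09}. An
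Aronszajn line $K$ is \emph{normal} if it is $\omega_1$-dense, has no
endpoints, and is \emph{non-stationary}. The last condition means that $K$ is
the union of a continuous increasing sequence of countable sets $K_\nu$,
$\nu<\omega_1$, such that no complementary interval of any $K_\nu$ has a first
or a last element. Every Suslin line contains a normal one.

\begin{maintheorem}\label{thm:main}
  If $\ZFC$ is consistent, then so is $\ZFC$ together with the following.
  \begin{enumerate}[label=\textup{(\arabic*)}]
    \item There is a Suslin line, and any two normal Suslin lines are
    isomorphic.
    \item Every set of $\omega_1$ reals embeds into every uncountable set of
    reals.
  \end{enumerate}
  Consequently, it is consistent that Suslin lines exist and have a one element
  basis $\{L\}$, and that the uncountable ccc linear orders have a two element
  basis $\{X,L\}$, where $X\seb\R$.
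\end{maintheorem}

We explain informally where the difficulty lies. An embedding of $L$ into one
of its suborders induces club-isomorphisms between cones of the tree of $L$. By
Sierpi\'nski's diagonal argument, $\omega_1$-many functions cannot take care of
all uncountable suborders, so this tree needs $\omega_2$-many essentially
different partial isomorphisms. Neither of the two kinds of Suslin tree that one
usually preserves has them. A free tree has no nontrivial ones, and those of a
coherent tree are locally finite modifications. On the other hand, it is
freeness that allows one to add an isomorphism and keep the tree Suslin. We
will therefore use up the freeness of a tree slowly, in such a way that some is
always left, also at limit stages.

We borrow several ideas. Adding isomorphisms with finite conditions and a
generic set of levels goes back to \cite{AS}. Forbidding cycles in a generic
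map is a device of Abraham, Rubin and Shelah \cite{ARS}, and a related
condition was used by Krueger and Stejskalov\'a \cite{KS} to add automorphisms
to a free Suslin tree. Our treatment of limit stages builds on the arguments of
Miyamoto \cite{Mi} and of Krueger and Moore \cite{KM}.

\medskip
\noindent\emph{Terminology and notation:} All trees have height $\omega_1$ and
countable levels, and a node of limit height is determined by its predecessors.
A tree may have several roots. We write $T_\xi$ for a level, $T\res C$ for the
union of the levels in $C$, and $t\res\xi$ for the predecessor of $t$ of height
$\xi$. The \emph{cone} $T[t]$ is the set of nodes comparable with $t$. A
\emph{subtree} is an uncountable downwards closed subset, and $T$ is
\emph{pruned} if all its cones are uncountable. A \emph{Suslin tree} is a
pruned tree without uncountable chains or antichains. In such a tree every node
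has two incomparable extensions, and every subtree contains a cone. When we
force with a tree, higher nodes are stronger conditions.

The level product of trees is denoted by $\otimes$, and the nodes of
$T^{\otimes n}$ are called \emph{tuples}. A \emph{projection} is a function
$w\mapsto(w(i_0),\dots,w(i_{m-1}))$, with repetitions allowed. A \emph{map}
from a tree $X$ into a tree $T$ is a level and order preserving function
$\pi:X\res C\to T$, where $C$ is a club. For $X'\seb X$ we let $\pi[X']$ be the
downwards closure of the image of $X'\res C$.

The letter $N$ always denotes a countable elementary submodel of a large enough
$H(\theta)$, and $\delta=N\cap\omega_1$. A \emph{chain of models} is a
continuous sequence $\tup{M_\nu:\nu<\omega_1}$ of countable elementary
submodels of $H(\omega_2)$ with $M_\nu\in M_{\nu+1}$.

\section{Preliminary analysis}

We begin with three standard facts which relate lines and trees; see \cite{To}
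for background.

\begin{fact}\label{fact:normal}
  Every Suslin line contains a normal Suslin line.
\end{fact}
\begin{proof}
  A Suslin line contains an Aronszajn line $A$, and suborders of ccc orders are
  ccc. Call two points of $A$ equivalent if there are countably many points
  between them. Keeping one point of each class and dropping the endpoints, we
  may assume that $A$ is $\omega_1$-dense. Fix a chain of models with
  $A\in M_0$. Remove from $A$ each point which is first or last in a
  complementary interval of some $A\cap M_\nu$; such a point is in
  $M_{\nu+1}\setm M_\nu$. If a complementary interval of $A\cap M_\nu$ has more
  than one point, then its interior has a countable cofinal and coinitial
  subset in $M_{\nu+1}$, and no point of this subset is removed. It follows
  that the remaining set $K$ is dense in $A$ and $\omega_1$-dense, and that the
  sets $K\cap M_\nu$, for $\nu$ limit, witness that it is non-stationary.
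\end{proof}

Let $K$ be a normal Suslin line, fix a chain of models with $K\in M_0$, and put
$K_\nu=K\cap M_\nu$. The \emph{tree of $K$} has the complementary intervals of
$K_\nu$ as its $\nu$-th level, and is ordered by reverse inclusion. Different
chains give trees which agree on a club. By a \emph{$\nu$-cell} we mean a point
of $K_\nu$ or a node of level $\nu$. The $\nu$-cells partition $K$ into convex
pieces, so they are linearly ordered.

\begin{fact}\label{fact:cells}
  The tree of $K$ is Suslin, and its nodes are intervals without endpoints.
  Between any two $\nu$-cells there is a point of $K_\nu$, and between any two
  points of $K_\nu$ there are infinitely many nodes of level $\nu$. If $t$ is
  either $K$ or a node of level less than $\nu$, then there is no first and no
  last $\nu$-cell contained in $t$.
\end{fact}

This follows by elementarity, since every subset of $K$ which belongs to
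$M_\nu$ has a countable cofinal and coinitial subset in $M_\nu$.

\begin{fact}\label{fact:line}
  Every Suslin tree is club-isomorphic to the tree of a normal Suslin line.
\end{fact}

To see this, restrict the tree to a club so that there are infinitely many
roots and every node has infinitely many immediate successors. Order each of
these sets like the rationals, and take the lexicographic order on the nodes of
successor height.

We next fix a way of describing how a node of level $\delta$ sits over $N$.

\begin{definition}
  Let $T\in N$ be a tree and $x\in T_\delta$. A \emph{neighborhood} of $x$ (in
  $N$) is a downwards closed $Y\seb T$ such that $Y\in N$ and $x\res\xi\in Y$
  for all $\xi<\delta$. If $Z\in N$ is a pruned subtree of $T$, then $x$ is
  \emph{generic for $Z$} if $Z$ is a neighborhood of $x$, and every
  neighborhood of $x$ contains $Z[x\res\xi]$ for some $\xi<\delta$.
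\end{definition}

By elementarity a neighborhood has nodes on every level. We do not require that
$x$ itself belong to $Y$ or to $Z$.

\begin{lemma}\label{lem:generic}
  Let $T$, $Z$ and $x$ be as above.
  \begin{enumerate}[label=\textup{(\arabic*)}]
    \item $x$ is generic for $Z$ iff $Z$ is a neighborhood of $x$ and each dense
    open subset of $Z$ in $N$ contains some $x\res\xi$ with $\xi<\delta$.
    \item Suppose every node of $Z$ has two incomparable extensions in $Z$. Then
    $Z$ is Suslin iff every node of $Z_\delta$ is generic for $Z$.
    \item Let $\pi\in N$ be a map from a neighborhood $X$ of $x$ into an
    Aronszajn tree, and let $y$ be a node of level $\delta$ with
    $\pi(x\res\nu)=y\res\nu$ for cofinally many $\nu<\delta$. Then the sets
    $\pi[X']$, for $X'\seb X$ a neighborhood of $x$, form a base for the
    neighborhoods of $y$. If $Z\seb X$ is Suslin and $x$ is generic for $Z$,
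    then $\pi[Z]$ is Suslin and $y$ is generic for it.
  \end{enumerate}
\end{lemma}
\begin{proof}
  For (1), the complement in $Z$ of a dense open set is downwards closed and
  contains no cone. Conversely, for downwards closed $Y$ the set of $z\in Z$
  such that $z\notin Y$ or $Z[z]\seb Y$ is dense open. Item (2) follows from
  (1).

  For (3), let $C$ be the club of $\pi$. Clearly each $\pi[X']$ is a
  neighborhood of $y$. Given a neighborhood $Y$ of $y$, let $X'$ consist of the
  $w\in X$ such that $\pi(w\res\nu)\in Y$ for all $\nu\le\hht(w)$ in $C$. This
  is a neighborhood of $x$, and $\pi[X']\seb Y$. Now let $Z$ be as stated. An
  uncountable antichain of $\pi[Z]$ would lift to one of $Z$, so $\pi[Z]$ is
  Suslin. Fix $z_0<x$. For each $z_1\ge z_0$ in $Z$, the subtree $\pi[Z[z_1]]$
  contains a cone of $\pi[Z]$. Hence the nodes $z\in Z\res C$ such that
  $\pi[Z[z_0]]$ contains the cone of $\pi[Z]$ at $\pi(z)$ are dense above
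  $z_0$. By (1) one of them lies below $x$, and so $y$ is generic for $\pi[Z]$.
\end{proof}

Now we come to the weak form of freeness that we will preserve. Let $U$ be a
Suslin tree. A subtree of $U^{\otimes n}$ is \emph{thin} if it is Suslin, and
none of its projections to two coordinates contains a product $U[s]\otimes U[t]$
of two cones. For example, $U$ itself, the diagonal of $U^{\otimes n}$, and the
graph of an automorphism of $U$ are thin. Cones of thin trees are thin.

\begin{definition}\label{df:good}
  A model $N$ containing $U$ is \emph{good for $U$} if there is an equivalence
  relation $\sim$ on $U_\delta$ such that:
  \begin{enumerate}[label=(G\arabic*)]
    \item Every cone of $U$ in $N$ meets infinitely many classes.
    \item Every tuple which lies in one class (i.e., whose coordinates are all
    equivalent) is generic for some thin tree in $N$.
    \item If $x_0,\dots,x_{k-1}$ are tuples, each lying in one class, and these
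    classes are distinct, then every neighborhood of their concatenation
    contains a product $Y_0\otimes\dots\otimes Y_{k-1}$, where $Y_i$ is a
    neighborhood of $x_i$.
  \end{enumerate}
\end{definition}

In particular every tuple of level $\delta$ is generic for a product of thin
trees, once its coordinates are grouped by classes. We will rearrange
coordinates in this way without comment.

\begin{lemma}\label{lem:good}
  Suppose $N$ is good for $U$.
  \begin{enumerate}[label=\textup{(\arabic*)}]
    \item $s\not\sim t$ iff $(s,t)$ is generic for $U\otimes U$. Thus $\sim$ is
    determined by $N$.
    \item A Suslin subtree $Z\in N$ of $U^{\otimes n}$ is thin iff each node of
    $Z_\delta$ lies in one class. The implication from right to left uses only
    \textup{(G1)}.
    \item A thin tree in $N$ has nodes of level $\delta$ in infinitely many
    classes.
    \item Every finite product of thin trees in $N$ is $\sigma$-distributive.
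  \end{enumerate}
\end{lemma}
\begin{proof}
  (1) If $s\not\sim t$, use (G3) and the fact that $s$ and $t$ are generic for
  $U$. If $s\sim t$, then (G2) gives a neighborhood of $(s,t)$ which contains no
  product of cones.

  (2) If a node of $Z_\delta$ has two inequivalent coordinates, then by (1) the
  corresponding projection of $Z$ contains a product of cones. Conversely, if a
  projection contains a product of cones, then it contains one in $N$. By (G1)
  this product has an inequivalent pair on level $\delta$.

  (3) The projection of the tree to its first coordinate contains a cone.

  (4) Let $W\in N$ be such a product and $w\in W\cap N$. By (3) there is
  $y\in W_\delta$ above $w$ whose components lie in distinct classes. By (G3)
  $y$ is generic for $W$, so it belongs to every dense open subset of $W$ in
  $N$. Now use elementarity.
\end{proof}

Recall that a Suslin tree $S$ is \emph{free} if
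$S[s_0]\otimes\dots\otimes S[s_{k-1}]$ is Suslin whenever the $s_i$ are
distinct nodes of one level. Jensen showed that $\dia$ gives a free Suslin tree
(see \cite{AS,KS}). From Lemma~\ref{lem:generic} we get the following.

\begin{fact}\label{fact:free}
  If $S$ is free, then every $N$ containing $S$ is good for $S$, with $\sim$
  being equality.
\end{fact}

For the rest of the paper we fix a Suslin tree $S$. Unless another tree is
specified, \emph{good} and \emph{thin} refer to $S$. A Suslin tree is
\emph{tame} if there is a map from a thin tree into each of its cones. The next
lemma lets us treat the nodes of a tame tree as if they were nodes of $S$.

\begin{lemma}\label{lem:tame}
  If $N$ is good and $T\in N$ is tame, then $N$ is good for the disjoint union
  $S\sqcup T$, with a relation that extends the one on $S_\delta$.
\end{lemma}
\begin{proof}
  The nodes of $T$ whose cone is contained in $\pi[Z]$, for some map $\pi$ from
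  a thin tree $Z$, form a dense open set. Thus every $u\in T_\delta$ is
  $\pi(x)$ for some such $\pi,Z\in N$ and $x\in Z_\delta$. The tuple $x$ lies in
  one class, and we put $u$ into that class. This does not depend on the
  choices. Indeed, suppose that also $u=\pi'(x')$, with $x'$ in another class.
  By (G3) there are neighborhoods $X$ of $x$ and $X'$ of $x'$ such that
  $\pi(w)=\pi'(w')$ for all $(w,w')\in X\otimes X'$ on a club of levels. Then
  $\pi$ is constant on these levels of $X$, which gives an uncountable chain in
  $T$.

  (G1) follows from Lemma~\ref{lem:good}(3). Let $y$ be a tuple from
  $S\sqcup T$ lying in one class. Choosing a preimage as above for each
  coordinate in $T$, we get a tuple $x$ from $S$ in that class, and a map
  $\pi\in N$ from a neighborhood of $x$ which sends $x$ to $y$. Now (G3)
  follows from (G3) for $S$ and Lemma~\ref{lem:generic}(3). For (G2), take a
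  thin $Z$ for which $x$ is generic. Passing to a cone, we may assume that $\pi$
  is defined on $Z$. Then $\pi[Z]$ is Suslin and $y$ is generic for it. Each of
  its nodes of level $\delta$ is the image of a node of $Z_\delta$, and so lies
  in one class. By Lemma~\ref{lem:good}(2), $\pi[Z]$ is thin.
\end{proof}

There are now two things to do. We need to add isomorphisms between lines with
tame trees while keeping models good, and we need to arrange that every Suslin
tree is tame.

\section{Safe forcings}

Suppose that $N$ is good and that $G$ is a generic filter containing an
$N$-generic condition. We call $N[G]$ a \emph{good extension} of $N$ if it is
good, and for each tuple $x$ lying in one class of $N$, every neighborhood of
$x$ in $N[G]$ contains a neighborhood of $x$ in $N$.

In this situation every thin $Z\in N$ is still thin, because the nodes of
$Z_\delta$ remain generic for $Z$. Also, equivalent nodes remain equivalent, by
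Lemma~\ref{lem:good}(1). Therefore a good extension of a good extension is a
good extension.

\begin{definition}
  A poset $\Q$ is \emph{safe} if the following holds whenever $N$ is good,
  $\Q\in N$, $p\in\Q\cap N$, and $F\seb S_\delta$ is a finite set of pairwise
  inequivalent nodes. There is an $N$-generic $q\le p$ forcing that $N[\dot G]$
  is a good extension of $N$ in which the members of $F$ are still pairwise
  inequivalent.
\end{definition}

Nothing is asked about models which are not good, so we do not require safe
posets to be proper.

\begin{lemma}\label{lem:ccc}
  Suppose $\Q$ is ccc, and remains ccc after forcing with any
  $\sigma$-distributive finite product of thin trees. Then $\Q$ is safe.
\end{lemma}
\begin{proof}
  Let $N$ be good with $\Q\in N$, and let $G$ be $\Q$-generic. We show that for
  every tuple $x$ of level $\delta$, each neighborhood of $x$ in $N[G]$ contains
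  one in $N$. It follows that the same relation $\sim$ witnesses that $N[G]$ is
  good, which is enough.

  Let $W\in N$ be a product of thin trees for which $x$ is generic. It is
  $\sigma$-distributive by Lemma~\ref{lem:good}(4). Let $\dot Y\in N$ be a name
  for a downwards closed set of tuples, and let $D$ be the set of
  $(w,q)\in W\times\Q$ such that $q\forces w\notin\dot Y$ or
  $q\forces W[w]\seb\dot Y$. This set is dense open. As $W$ forces that $\Q$ is
  ccc and adds no countable sequences, there is a dense open set of $w\in W$
  for which $\{w\}\times A\seb D$ for some countable predense $A\seb\Q$. Some
  $x\res\xi$ with $\xi<\delta$ is in this set, and $G$ meets the corresponding
  $A$. So if $\dot Y^G$ is a neighborhood of $x$, then it contains
  $W[x\res\xi]$.
\end{proof}

The finite set $F$ in the definition of safety is there to prevent too many
classes from merging at a limit stage.

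\begin{lemma}\label{lem:iteration}
  Suppose that $S$ is free, and let
  $\tup{\P_\alpha,\dot\Q_\alpha:\alpha<\lambda}$ be a countable support
  iteration of safe posets. Then $\P_\beta$ is proper for all
  $\beta\le\lambda$, and for $\alpha<\beta$ every thin tree of $V[G_\alpha]$ is
  thin in $V[G_\beta]$.
\end{lemma}
\begin{proof}
  Let $N$ contain $S$ and the iteration, and write $N_\alpha=N[G_\alpha]$. By
  Fact~\ref{fact:free}, $N_0$ is good. So it is enough to prove the following,
  by induction on $\beta\in N\cap(\lambda+1)$.
  \begin{itemize}
    \item[$(*)$] Let $\alpha\in N\cap\beta$. Suppose that $q\in\P_\alpha$ is
    $N$-generic and forces that $N_\alpha$ is good, that
    $\dot p\in\P_\beta\cap N$ and $\dot p\res\alpha\in\dot G_\alpha$, and that
    $\dot F$ is a finite set of pairwise inequivalent nodes. Then some
    $N$-generic $q'\in\P_\beta$ with $q'\res\alpha=q$ forces that
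    $\dot p\in\dot G_\beta$, and that $N_\beta$ is a good extension of
    $N_\alpha$ in which the members of $\dot F$ are pairwise inequivalent.
  \end{itemize}
  The successor step follows from the induction hypothesis and the definition
  of safety. Let $\beta$ be a limit, and let $\alpha=\beta_0<\beta_1<\cdots$ be
  cofinal in $N\cap\beta$ and belong to $N$. Let $D_n$ list the dense open
  subsets of $\P_\beta$ in $N$, and let $s_n$ list $S\cap N$ with infinitely
  many repetitions. Let $(x_n,\dot Y_n)$ list all pairs formed by a tuple of
  level $\delta$ and a $\P_\beta$-name in $N$ for a downwards closed set of
  tuples of the same length.

  We define $q_n\in\P_{\beta_n}$ and names $\dot p_n,\dot F_n$ which satisfy the
  hypotheses of $(*)$ at $\beta_n$, starting with $q,\dot p,\dot F$. Given
  these, work in $V[G_{\beta_n}]$ with $q_n\in G_{\beta_n}$. Choose
  $p_{n+1}\le p_n$ in $D_n\cap N$ with $p_{n+1}\res\beta_n\in G_{\beta_n}$. If
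  possible, choose it so as to force $x_n\res\xi\notin\dot Y_n$ for some
  $\xi<\delta$. Using (G1), obtain $F_{n+1}$ by adding to $F_n$ a node above
  $s_n$ which is equivalent to no member of $F_n$. Back in $V$, apply $(*)$ to
  $q_n$, $\dot p_{n+1}\res\beta_{n+1}$ and $\dot F_{n+1}$ to get $q_{n+1}$. As
  in the usual proof that properness is preserved (see \cite{Ab}),
  $q'=\bigcup_nq_n$ forces every $\dot p_n$ into $\dot G_\beta$, and so it is
  $N$-generic.

  Let $G_\beta$ contain $q'$. Suppose that $\dot Y_n^{G_\beta}$ is a
  neighborhood of $x_n$. Let $Y'$ be the set of $y$ such that no $p\le p_n$ with
  $p\res\beta_n\in G_{\beta_n}$ forces $y\notin\dot Y_n$. Then $Y'$ is downwards
  closed, it belongs to $N_{\beta_n}$, and it is contained in
  $\dot Y_n^{G_\beta}$. By elementarity and the choice of $p_{n+1}$, it is a
  neighborhood of $x_n$. We have shown:
  \begin{itemize}
    \item[$(\dagger)$] Every neighborhood of a tuple in $N_\beta$ contains a
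    neighborhood of it in some $N_{\beta_n}$.
  \end{itemize}

  The relations $\sim_n$ of the models $N_{\beta_n}$ increase with $n$. Let
  $\sim$ be their union. The members of $\bigcup_nF_n$ are pairwise
  inequivalent, which gives (G1) and the statement about $F$. Property (G3)
  follows from $(\dagger)$ and (G3) in $N_{\beta_n}$ for large $n$. If $x$ lies
  in one $\sim_n$-class, then by $(\dagger)$ and the induction hypothesis each
  neighborhood of $x$ in $N_\beta$ contains one in $N_{\beta_n}$. Hence the thin
  trees in $N_{\beta_n}$ stay thin, and $x$ stays generic for one of them. As
  every tuple in one $\sim$-class lies in one $\sim_n$-class for some $n$, we
  have (G2). Taking $n=0$ shows that $N_\beta$ is a good extension of
  $N_\alpha$.
\end{proof}

We turn to the forcing which adds an isomorphism. Assume $\CH$, and let $K^0$
and $K^1$ be normal Suslin lines with trees $T^0$ and $T^1$, which we regard as
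disjoint. A \emph{decoration of level $\nu$} is an equivalence relation $E$ on
$T^0_\nu\sqcup T^1_\nu$ such that, for $i<2$, between any two points of
$K^i_\nu$ there are nodes from infinitely many $E$-classes. Equality is a
decoration, by Fact~\ref{fact:cells}. Fix an enumeration of all decorations in
type $\omega_1$. The \emph{index} of a decoration is its position in this
enumeration. Below we identify points with their singletons, and $c<c'$ means
that $c$ lies entirely to the left of $c'$.

\begin{definition}
  A condition in $\P(K^0,K^1)$ is a triple $p=(A,\tup{E_\nu:\nu\in A},f)$ such
  that:
  \begin{enumerate}[label=(P\arabic*)]
    \item $A\seb\omega_1$ is finite and $E_\nu$ is a decoration of level $\nu$.
    If $\mu<\nu$ are in $A$, then the index of $E_\mu$ is less than $\nu$.
    \item $f$ is a finite injective function. It sends points of $K^0$ to points
    of $K^1$, and nodes of $T^0\res A$ to nodes of $T^1$ of the same level.
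    \item For $c,c'\in\dom(f)$, $c<c'$ iff $f(c)<f(c')$.
    \item For $c\in\dom(f)$ and $\nu\in A$, $c$ is contained in a node
    $t\in T^0_\nu$ iff $f(c)$ is contained in a node $t'\in T^1_\nu$. In this
    case $t\in\dom(f)$ and $f(t)=t'$.
    \item For $\nu\in A$, consider the multigraph on the $E_\nu$-classes which
    has an edge from the class of $t$ to the class of $f(t)$ for each
    $t\in T^0_\nu\cap\dom(f)$. It has no cycles, where loops and double edges
    count as cycles.
  \end{enumerate}
  The order is coordinate-wise reverse inclusion.
\end{definition}

This poset has size $\omega_1$. For a generic filter $G$, let $A_G$ be the union
of the sets $A_p$ and let $h$ be the union of the functions $f_p$, for $p\in G$.

\begin{lemma}\label{lem:extension}
  $A_G$ is unbounded in $\omega_1$, $h$ is an isomorphism from $K^0$ onto $K^1$,
  and $h$ is a level and order preserving bijection from $T^0\res A_G$ onto
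  $T^1\res A_G$.
\end{lemma}
\begin{proof}
  Any large enough level, with any decoration, can be added to a condition. By
  symmetry it remains to show that, given $p=(A,\vec E,f)$, any point or any
  node of $T^0\res A$, say $c$, can be added to $\dom(f)$. By induction we may
  assume that the nodes of $T^0\res A$ which properly contain $c$ are in
  $\dom(f)$. Let $t$ be the smallest of them. If there is none, let $t=K^0$ and
  read $f(t)$ as $K^1$.

  If $A$ has no element above the level of $t$, then $c$ is a point. We send it
  to a point of $f(t)$ in the corresponding position. Otherwise let $\nu$ be the
  least such element (the least element of $A$, if $t=K^0$). Then $c$ is a
  $\nu$-cell, and every member of $\dom(f)$ properly contained in $t$ is
  contained in a $\nu$-cell in $\dom(f)$. By Fact~\ref{fact:cells} there are two
  points of $K^1_\nu\cap f(t)$ which lie, relative to the images of these
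  $\nu$-cells, in the position that corresponds to $c$. If $c$ is a point, send
  it to one of them. If $c$ is a node, send it to a node of level $\nu$ between
  them whose $E_\nu$-class contains neither $c$ nor any node that occurs in $f$.
  This creates no cycle.
\end{proof}

\begin{theorem}\label{thm:iso}
  If $T^0$ and $T^1$ are tame, then $\P=\P(K^0,K^1)$ is safe.
\end{theorem}
\begin{proof}
  Let $N$, $p$ and $F$ be as in the definition of safety. By elementarity we may
  assume that the parameters used to define $\P$ are in $N$, so that
  $K^i\cap N=K^i_\delta$. By Lemma~\ref{lem:tame}, $N$ is good for
  $U=S\sqcup T^0\sqcup T^1$. In this proof tuples and thin trees refer to $U$,
  and a \emph{class} is a class of the relation $\sim$ on $U_\delta$.

  Using (G1), choose a set $\Pi$ of classes, including those of the members of
  $F$, such that every cone of $U$ in $N$ meets infinitely many classes in $\Pi$
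  and infinitely many outside $\Pi$. Merge the classes in $\Pi$ into a single
  one, and restrict the resulting relation to $T^0_\delta\sqcup T^1_\delta$.
  This is a decoration of level $\delta$. Let $q$ be obtained from $p$ by adding
  the level $\delta$ with this decoration. We show that $q$ is as required.

  For a generic $G$ containing $q$, join the class of $t$ to the class of $h(t)$
  for each $t\in T^0_\delta$. By (P5) the resulting multigraph is a forest, and
  no two members of $\Pi$ are in the same component. Write $s\approx t$ if the
  classes of $s$ and $t$ are in the same component. Then $\approx$ satisfies
  (G1), and the members of $F$ are pairwise $\approx$-inequivalent.

  A \emph{diagram} is a pair $(z,\Gamma)$, where $z$ is a tuple of level
  $\delta$ without repetitions, and $\Gamma$ is a set of pairs $(i,j)$ of
  indices with $h(z(i))=z(j)$. Its \emph{graph} has as vertices the classes met
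  by $z$, and has an edge for each member of $\Gamma$, so it is a forest. The
  diagram is \emph{full} if any two $\approx$-equivalent coordinates of $z$ have
  their classes in the same component of this graph. A tuple $w$ of the same
  length as $z$ \emph{satisfies} $\Gamma$ if its level is in $A_G$ and
  $h(w(i))=w(j)$ for all $(i,j)\in\Gamma$. This property passes to the
  predecessors of $w$ with level in $A_G$.

  Finally, a condition $r$ \emph{ends with} a tuple $w$ of level $\nu$, relative
  to $\Gamma$, if $\nu=\max A_r$, all points which occur in $f_r$ are in
  $K^0_\nu\cup K^1_\nu$, and $f_r(w(i))=w(j)$ for all $(i,j)\in\Gamma$. We will
  use the following observation twice.
  \begin{itemize}
    \item[$(\ddagger)$] If $r\in G$, and $w$ satisfies $\Gamma$ and has large
    enough level $\nu$, then some extension of $r$ ends with $w$.
  \end{itemize}
  To see this, take a condition in $G$ below $r$ which mentions $\nu$ and the
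  pairs $(w(i),w(j))$. Discard its levels above $\nu$, their nodes, and its
  points outside $K^0_\nu\cup K^1_\nu$.

  For $r\le q$, let $r^-$ be the part of $r$ which consists of the levels below
  $\delta$, their nodes, and the points in $N$. By (P1) and (P4), $r^-$ is a
  condition in $N$. A \emph{trace} of $r$ is a pair $(z,\Gamma)$ such that $z$
  is a nonempty tuple of level $\delta$ without repetitions which includes all
  nodes of level $\delta$ occurring in $f_r$, and
  $\Gamma=\{(i,j):f_r(z(i))=z(j)\}$.

  \begin{claim}\label{cl:amalg}
    Let $(z,\Gamma)$ be a trace of $r\le q$. If $r'\in N$ extends $r^-$ and ends
    with $z\res\nu$, then $r'$ is compatible with $r$. Moreover, $q$ forces that
    $A_G\cap\delta$ is cofinal in $\delta$.
  \end{claim}
  \begin{proof}
    We check that the union of $r$ and $r'$ is a condition. Each level, with its
    decoration and its edges, comes entirely from $r'$ or entirely from $r$,
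    which gives (P1) and (P5). Let $c\in\dom(f_r)\setm\dom(f_{r^-})$. Then
    $c\seb z(i)$ and $f_r(c)\seb z(j)$ for some $(i,j)\in\Gamma$. Since $f_{r'}$
    sends $z(i)\res\nu$ to $z(j)\res\nu$, (P4) holds for $c$ at the levels of
    $r'$. Any $c'\in\dom(f_{r'})$ either contains $z(i)\res\nu$ or is disjoint
    from it, so it compares with $c$ as it does with $z(i)\res\nu$. The same is
    true of the images, and so (P3) holds. What remains is clear.

    For all large enough $\nu<\delta$ there is such an $r'$. Indeed, add to
    $r^-$ the level $\nu$, decorated by equality, and the pairs
    $(z(i)\res\nu,z(j)\res\nu)$ for $(i,j)\in\Gamma$. The last assertion follows
    by density.
  \end{proof}

  The next claim is the main use of the absence of cycles.

  \begin{claim}\label{cl:lift}
    Let $q\in G$. Suppose that $(x,\Delta)$ is a full diagram, and that
    $(z,\Gamma)$ is a diagram with $x$ an initial part of $z$ and
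    $\Delta\seb\Gamma$. For every neighborhood $Y\in N$ of $z$ there is a
    neighborhood $X\in N$ of $x$ with the following property. Each node of $X$
    of height at least $\delta$ which satisfies $\Delta$ is the projection of a
    node of $Y$ which satisfies $\Gamma$.
  \end{claim}
  \begin{proof}
    We use induction on the number of classes met by $z$ but not by $x$. By
    fullness, each component of the graph of $(z,\Gamma)$ contains at most one
    component of the graph of $(x,\Delta)$. So if the number is $0$, then
    $\Gamma=\Delta$, as a further edge would close a cycle. In this case let $X$
    be the projection of $Y$.

    Otherwise there is a class $e$, met by $z$ but not by $x$, which lies on at
    most one edge of $\Gamma$. Let $z_e$ consist of the coordinates of $z$ in
    $e$, and $z'$ of the others. By (G3), $Y$ contains $Y'\otimes Y_e$ for some
    neighborhoods $Y'$ of $z'$ and $Y_e$ of $z_e$. If $e$ lies on no edge, apply
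    the induction hypothesis to $z'$ and $Y'$, and recall that $Y_e$ has nodes
    on every level.

    Suppose that $e$ lies on the edge $(i,j)$, and that $z(j)\in e$; the case
    $z(i)\in e$ is symmetric. The projection of $Y_e$ to the coordinate $j$ is a
    neighborhood of $z(j)$. Since $U$ is Suslin in $V$, this projection contains
    $U[z(j)\res\nu]$ for some $\nu<\delta$, and by Claim~\ref{cl:amalg} we can
    take $\nu\in A_G$. Let
    \[
      Y''=\{w\in Y':w(i)\in U[z(i)\res\nu]\}.
    \]
    This is a neighborhood of $z'$ in $N$. If $w\in Y''$ has its level in
    $A_G\setm\delta$, then $h(w(i))$ is above $z(j)\res\nu$, so it is the
    coordinate $j$ of some node of $Y_e$. Thus $w$ is the projection of a node
    of $Y$ which satisfies the edge $(i,j)$. Now apply the induction hypothesis
    to $z'$, $\Gamma\setm\{(i,j)\}$ and $Y''$.
  \end{proof}

  \begin{claim}\label{cl:generic}
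    $q$ is $N$-generic.
  \end{claim}
  \begin{proof}
    Let $D\in N$ be dense open, let $r\le q$, and let $(z,\Gamma)$ be a trace of
    $r$. Let $Y$ be the set of tuples $w$ such that no extension of $r^-$ in $D$
    ends with any $w'\le w$. This set is downwards closed and belongs to $N$.

    Suppose that $Y$ is a neighborhood of $z$, and take a generic $G$ containing
    $r$. Apply Claim~\ref{cl:lift} with $x=(z(0))$ and $\Delta=\emptyset$. We
    get nodes of $Y$ of arbitrarily large height which satisfy $\Gamma$. By
    $(\ddagger)$, a condition in $G\cap D$ below $r^-$ has an extension which
    ends with one of them. This contradicts the definition of $Y$.

    So $z\res\xi\notin Y$ for some $\xi<\delta$. By elementarity, some extension
    of $r^-$ in $D\cap N$ ends with a predecessor of $z$. By
    Claim~\ref{cl:amalg} it is compatible with $r$.
  \end{proof}

  From now on fix a generic $G$ containing $q$. For a diagram $(x,\Delta)$ and a
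  downwards closed set $X$, let $X^\Delta$ be the set of tuples which have
  arbitrarily high extensions in $X$ satisfying $\Delta$. A member of $X^\Delta$
  has such extensions on every higher level in $A_G$. Since levels are
  countable, $X^\Delta$ is pruned. If $X\in N$ is a neighborhood of $x$, then
  $x\res\nu$ is in $X$ and satisfies $\Delta$ for cofinally many $\nu<\delta$.
  So by elementarity $X^\Delta$ is a neighborhood of $x$ in $N[G]$.

  \begin{claim}\label{cl:nbhd}
    If $(x,\Delta)$ is a full diagram, then every neighborhood of $x$ in $N[G]$
    contains $X^\Delta$ for some neighborhood $X\in N$ of $x$.
  \end{claim}
  \begin{proof}
    Let $\dot B\in N$ be a name for a downwards closed set such that
    $\dot B^G$ is a neighborhood of $x$. Choose $r\le q$ in $G$ which forces
    that all proper predecessors of $x$ are in $\dot B$, and such that
    $f_r(x(i))=x(j)$ for all $(i,j)\in\Delta$. Let $(z,\Gamma)$ be a trace of
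    $r$ with $x$ an initial part of $z$, and let $\rho$ be the projection to
    this initial part. Let $Y\in N$ be the set of tuples $w$ for which there are
    no $w'\le w$ and $r'\le r^-$ such that $r'$ ends with $w'$ and forces
    $\rho(w')\notin\dot B$. By elementarity and Claim~\ref{cl:amalg}, $Y$ is a
    neighborhood of $z$. Let $X$ be given by Claim~\ref{cl:lift}.

    Suppose that $u\in X^\Delta\setm\dot B^G$, and choose $r'\le r^-$ in $G$
    forcing $u\notin\dot B$. There are arbitrarily high $w\in Y$ which satisfy
    $\Gamma$ and have $\rho(w)\ge u$. By $(\ddagger)$, some extension of $r'$
    ends with such a $w$. It forces $\rho(w)\notin\dot B$, contrary to $w\in Y$.
  \end{proof}

  We can now verify that $N[G]$ is a good extension. By
  Lemma~\ref{lem:generic}(3), what we prove about tuples without repetitions
  passes to their projections. If $x$ lies in one class, then $(x,\emptyset)$ is
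  full and $X^\emptyset\in N$ for all $X\in N$. So by Claim~\ref{cl:nbhd} every
  neighborhood of $x$ in $N[G]$ contains one in $N$. In particular $U$ is still
  Suslin. It remains to check (G2) and (G3) for $\approx$. Note that a tuple in
  one $\approx$-class is a projection of some $x$ such that $(x,\Delta)$ is a
  diagram with connected graph, for a suitable $\Delta$.

  For (G3), let $(x_i,\Delta_i)$, $i<k$, be connected diagrams in distinct
  $\approx$-classes. Together they form a full diagram $(x,\Delta)$. By (G3) in
  $N$, any neighborhood $X\in N$ of $x$ contains a product $\bigotimes_iX_i$ of
  neighborhoods of the $x_i$, and then
  $X^\Delta\supseteq\bigotimes_iX_i^{\Delta_i}$. Now use Claim~\ref{cl:nbhd}.

  For (G2), let $(x,\Delta)$ be a connected diagram. Split $x$ according to
  classes into $x_0,\dots,x_{k-1}$, and let $Z_v\in N$ be a thin tree for which
  $x_v$ is generic. Passing to cones, we may assume that the nodes of level
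  $\delta$ in $W=\bigotimes_{v<k}Z_v$ have no repetitions. Since $x$ is generic
  for $W$ over $N$, Claim~\ref{cl:nbhd} shows that it is generic for
  $W^\Delta$ over $N[G]$.

  We claim that $W^\Delta$ is thin. Let $y=(y_0,\dots,y_{k-1})$ be one of its
  nodes of level $\delta$. As $\delta\in A_G$, $(y,\Delta)$ is a diagram. Each
  $y_v$ is a node of $Z_v$, so it lies in one class. These $k$ classes are
  distinct. Otherwise the path from the class of $x_v$ to the class of $x_{v'}$
  in the graph of $(x,\Delta)$, for some $v\ne v'$, would give a closed walk
  with distinct edges in the graph of $(y,\Delta)$. Thus $y$ is generic for $W$
  over $N$, and $(y,\Delta)$ is connected, hence full. By Claim~\ref{cl:nbhd},
  $y$ is generic for $W^\Delta$ over $N[G]$. By Lemma~\ref{lem:generic}(2),
  $W^\Delta$ is Suslin. Each of its nodes of level $\delta$ lies in one
  $\approx$-class, so by Lemma~\ref{lem:good}(2) it is thin, and so are its
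  projections. This proves (G2).

  Thus $N[G]$ is good for $U$ with the relation $\approx$. Restricting
  $\approx$ to $S_\delta$ finishes the proof.
\end{proof}

\section{Consistency results}

We still have to deal with the Suslin trees which are not tame. Say that a tree
$W$ \emph{captures} a tree $T$ if one can assign to each $w\in W$ a chain
$B(w)\seb T$, increasing with $w$, so that for every $\xi<\omega_1$ the set
\[
  D_\xi=\{w\in W:B(w)\cap T_\xi\neq\emptyset\}
\]
is dense in $W$. This persists in extensions with the same $\omega_1$. If some
$w$ forces that $T$ has a cofinal branch, then $W[w]$ captures $T$.

\begin{lemma}\label{lem:capture}
  Let $T$ be a Suslin tree.
  \begin{enumerate}[label=\textup{(\arabic*)}]
    \item If no finite product of thin trees captures $T$, then the poset of
    finite specializing functions for $T$ is safe.
    \item If a thin tree captures $T$, then there is a map from it into $T$.
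    \item Assume $\CH$. Let $Z_0,\dots,Z_{k-1}$ be thin, $k\ge2$, and suppose
    that their product captures $T$. For $i<2$ let $K^i$ be a normal Suslin line
    whose tree is club-isomorphic to $Z_i$. If $G$ is
    $\P(K^0,K^1)$-generic and $\omega_1$ is preserved, then
    $Z_0\otimes Z_2\otimes\dots\otimes Z_{k-1}$ captures $T$ in $V[G]$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (1) A cone of a product of thin trees is again such a product. Hence $T$
  remains Aronszajn after forcing with any $\sigma$-distributive product of thin
  trees. The specializing poset of an Aronszajn tree is ccc \cite{BMR}, so
  Lemma~\ref{lem:ccc} applies.

  (2) Let $Z$ be the thin tree. As $Z$ is Suslin, there is a club of limit
  ordinals $\nu$ such that $Z_\nu\seb D_\xi$ for all $\xi<\nu$. For such $\nu$
  and $z\in Z_\nu$, the chain $B(z)$ meets every level below $\nu$. Since $z$
  has an extension in $D_\nu$, some node of $T_\nu$ lies above this part of
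  $B(z)$. This node is unique, and we send $z$ to it.

  (3) Identify the tree of $K^i$ with $Z_i$ on a club $C$. For $z\in Z_0$ and
  $w$ of the same level in the product of $Z_2,\dots,Z_{k-1}$, let $B'(z,w)$ be
  the union of the chains $B(z\res\nu,h(z\res\nu),w\res\nu)$, for
  $\nu\le\hht(z)$ in $A_G\cap C$. We must check density, so fix $(z,w)$, $\xi$
  and a condition $p$. By the proof of Lemma~\ref{lem:extension}, we may assume
  that $\nu=\max A_p$ is in $C$, that all points of $p$ are in
  $K^0_\nu\cup K^1_\nu$, and that some $z'\ge z$ of level $\nu$ is in
  $\dom(f_p)$. Choose $w'\ge w$ of level $\nu$, and then
  $(z_0,z_1,w'')\in D_\xi$ above $(z',f_p(z'),w')$, on a large level $\mu\in C$.
  Add to $p$ the level $\mu$, decorated by equality, and the pair $(z_0,z_1)$.
  The result is a condition, and it forces that $B'(z_0,w'')$ meets $T_\xi$.
\end{proof}

For sets of reals we use a version of the forcing of Abraham, Rubin and Shelah
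\cite{ARS}. We include their argument, since we need the chain condition to
hold also in extensions.

\begin{lemma}\label{lem:reals}
  Assume $\CH$. Let $X,Y\seb\R$, and suppose that $Y$ meets every interval in an
  uncountable set. There is a safe poset of size at most $\omega_1$ which adds
  an increasing function from $X$ into $Y$.
\end{lemma}
\begin{proof}
  Fix a chain of models which covers $\R$, with $Y\in M_0$, and let $\rk(x)$ be
  the least $\nu$ with $x\in M_\nu$. The conditions are the finite increasing
  functions $f\seb X\times Y$ such that $\rk(x)<\rk(f(x))<\rk(x)+\omega$, and
  $\rk$ is injective on the range of $f$. Every interval has points of $Y$ of
  each successor rank, so the generic function is total. By Lemma~\ref{lem:ccc}
  it is enough to show that this poset is ccc in every extension without new
  reals. We use the following statement.
  \begin{itemize}
    \item[$(\star)$] Let $H\seb\R^m$ be a closed set in $M_\gamma$, and let
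    $z\in H$ have no coordinate in $M_\gamma$. Let $R$ be a set of pairs $(i,j)$
    with $\rk(z_i)<\rk(z_j)$, such that distinct pairs have distinct values of
    $\rk(z_j)$. Then there are $z',z''\in H$ which differ in every coordinate,
    and such that $z'_i<z''_i$ iff $z'_j<z''_j$, for all $(i,j)\in R$.
  \end{itemize}
  This is proved by induction on $m$, the case $m=0$ being trivial. Write
  $z=(a,b)$, where $b$ consists of the coordinates of the largest rank $\nu+1$.
  The section $H_a$ belongs to $M_\nu$, so it has a point in $M_\nu$, and this
  point differs from $b$ in every coordinate. Hence $H_a$ meets two compact
  rational boxes $I$ and $J$ whose sides are disjoint in every coordinate. The
  set of $a'$ such that $H_{a'}$ meets both $I$ and $J$ is closed, belongs to
  $M_\gamma$, and contains $a$. The induction hypothesis gives $a',a''$ in this
  set. Extend one of them by a point of $I$ and the other by a point of $J$. At
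  most one pair in $R$ involves a coordinate of $b$, and one of the two choices
  takes care of it.

  Now consider uncountably many conditions $f_\alpha$ in an extension without
  new reals. We may assume that they form a $\Delta$-system, and that outside
  the root $f_\alpha$ consists of the pairs $(x^\alpha_i,y^\alpha_i)$, $i<n$. We
  may also assume that the ranks of these pairs increase from one condition to
  the next, and that fixed rational intervals separate the pairs from each other
  and from the root. Then $f_\alpha$ and $f_\beta$ are compatible provided that
  $(x^\alpha_i-x^\beta_i)(y^\alpha_i-y^\beta_i)>0$ for all $i<n$. The closure
  $H$ of the set of these $2n$-tuples is coded by a real, so it belongs to some
  $M_\gamma$. By $(\star)$, two points of $H$ satisfy the inequalities. These
  are open conditions, so two of the given tuples satisfy them as well.
\end{proof}

The next lemma is well known when the iterands are proper. Here we only know
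that the initial segments of the iteration are.

\begin{lemma}\label{lem:size}
  Assume $\GCH$. Consider a countable support iteration of length at most
  $\omega_2$ in which every $\P_\alpha$ is proper, and every iterand is forced
  to have its underlying set contained in $\omega_1$. Then for $\alpha<\omega_2$,
  $\P_\alpha$ forces $\CH$ and $2^{\omega_1}=\omega_2$. If the length is
  $\omega_2$, then $\P_{\omega_2}$ has the $\omega_2$-cc.
\end{lemma}
\begin{proof}
  We may assume that the iterands are separative. Let $G(\gamma)$ denote the
  generic filter for the iterand at $\gamma$. For $\alpha<\omega_2$, let
  $\mathcal B_\alpha$ be the $\sigma$-subalgebra of the completion of
  $\P_\alpha$ generated by the Boolean values $\|\xi\in G(\gamma)\|$, for  $\xi<\omega_1$ and $\gamma<\alpha$. It has size at most $\omega_1$. We show by
  induction that it is dense.

  Let $p\in\P_\alpha$. For each $\gamma$ in the support of $p$, choose a maximal
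  antichain $A_\gamma\seb\mathcal B_\gamma$ such that each $b\in A_\gamma$
  decides $p(\gamma)$ to be some $\xi_{\gamma,b}$. Take $N$ containing these
  objects, and consider
  \[
    \bigwedge_{\gamma}\ \bigvee_{b\in A_\gamma\cap N}
    \bigl(b\wedge\|\xi_{\gamma,b}\in G(\gamma)\|\bigr).
  \]
  This element is in $\mathcal B_\alpha$, and it forces that $p$ is in the
  generic filter. It is nonzero because any $N$-generic extension of $p$ lies
  below it.

  The cardinal arithmetic now follows by counting names, using properness for
  $\CH$. The $\omega_2$-cc follows by applying the $\Delta$-system lemma to the
  supports.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Start with a model of $\GCH+\dia$, and let $S$ be a free Suslin tree. We
  define a countable support iteration of length $\omega_2$. A bookkeeping
  function presents an element of $H(\omega_2)$ of the current model at each
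  stage, in such a way that each element of $H(\omega_2)$ of each intermediate
  model is presented cofinally often. We force as follows, and trivially in all
  other cases.
  \begin{itemize}
    \item For a pair of normal Suslin lines with tame trees, we use
    $\P(K^0,K^1)$.
    \item For a Suslin tree which is not captured by any finite product of thin
    trees, we use its specializing poset.
    \item For a pair $X,Y$ as in Lemma~\ref{lem:reals}, we use the poset given
    there.
  \end{itemize}
  Inductively, $\CH$ holds at each stage by Lemma~\ref{lem:size}. So the next
  iterand has size at most $\omega_1$, and it is safe by Theorem~\ref{thm:iso},
  Lemma~\ref{lem:capture} or Lemma~\ref{lem:reals}. By
  Lemma~\ref{lem:iteration} the iteration is proper, and thin trees stay thin.
  In particular $S$ is Suslin in the final model $V[G]$, so there is a Suslin
  line. By the $\omega_2$-cc, each element of $H(\omega_2)$ of $V[G]$ appears at
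  an intermediate stage.

  Suppose that $K^0$ and $K^1$ are normal Suslin lines with tame trees in
  $V[G]$. We may take their underlying sets to be $\omega_1$. Non-stationarity
  and tameness are witnessed by objects of size $\omega_1$, while being ccc,
  Aronszajn, Suslin or thin is downwards absolute. So the lines have the same
  properties at all late enough stages. Therefore we forced with $\P(K^0,K^1)$
  cofinally often, and the lines are isomorphic.

  To prove (1), it remains to show that every Suslin tree of $V[G]$ is tame.
  Since cones of Suslin trees are Suslin, it is enough to find a map from a thin
  tree into any given Suslin tree $T$. The tree $T$ was presented and was not
  specialized, so in some intermediate model it is captured by a product of thin
  trees $Z_0,\dots,Z_{k-1}$. Choose the model and the trees so that $k$ is as
  small as possible. Suppose that $k\ge2$. The trees $Z_0$ and $Z_1$ are thin,
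  hence tame, in $V[G]$. By Fact~\ref{fact:line} there are normal Suslin lines
  $K^0$ and $K^1$ with trees club-isomorphic to them. By the previous paragraph
  we forced with $\P(K^0,K^1)$ at arbitrarily late stages. By
  Lemma~\ref{lem:capture}(3), after such a stage $k-1$ thin trees capture $T$,
  a contradiction. So $k=1$, and Lemma~\ref{lem:capture}(2) gives the map.

  For (2), note that every uncountable set of reals contains an isomorphic copy
  of a set $Y$ of size $\omega_1$ which meets every interval in an uncountable
  set. If $X$ is any set of $\omega_1$ reals, then the pair $X,Y$ was presented,
  so $X$ embeds into $Y$.

  Finally, let $L$ be a normal Suslin line and $X$ a set of $\omega_1$ reals. By
  (1) and Fact~\ref{fact:normal}, $L$ embeds into every Suslin line. An
  uncountable ccc linear order which is not a Suslin line is separable. It then
  contains a copy of an uncountable set of reals, and by (2) a copy of $X$.
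\end{proof}

\section{Final remarks and open questions}

In our model the line $L$ is minimal, and it is isomorphic to its reverse and to
each of its nonempty open intervals. Every Suslin line contains two disjoint
copies of $L$, and hence an uncountable increasing function whose domain and
range are disjoint. Thus no Suslin line is $2$-entangled. So the existence of a
Suslin line does not imply the existence of one like those of \cite{Kr20,CLN}.

By Fact~\ref{fact:line}, any two Suslin trees are club-isomorphic in the model.
Also, a dense complete Suslin line without endpoints or separable intervals has
a dense Aronszajn suborder, and by the proof of Fact~\ref{fact:normal} it has a
dense normal one. So it is the completion of $L$, which is the situation asked
about in \cite[Question 8.6]{SF}. Note that these two consequences only concern
completions. They do not compare a Suslin line with its dense suborders, which
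is what a basis theorem has to do.

We make no claim about the Aronszajn lines of the model which have no Suslin
suborder. In particular, Theorem~\ref{thm:main} does not give a finite basis for
all uncountable linear orders.

Item (2) of Theorem~\ref{thm:main} contradicts $\CH$, but we know of no such
obstruction to item (1), and minimal Suslin lines exist under $\dia^+$. Is it
consistent with $\CH$ that Suslin lines exist and have a one element basis? In
the other direction, our use of countable supports gives $2^\omega=\omega_2$.
Is item (1) consistent with $2^\omega>\omega_2$?

\end{document}
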